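\documentclass[11pt]{amsart}
\usepackage{geometry,amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lm}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Conjecture}{Conjecture}
\newcommand{\R}{\mathbb R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cW}{\mathcal W}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\epsilon}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\Hess}{\operatorname{Hess}}

\title[Noncollision singularities and Baire category]{Noncollision singularities and Baire category in the $N$-body problem with arbitrary masses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the singular solutions of the Newtonian $N$-body problem in $\R^3$, for every $N$ and all positive masses. We prove that their initial conditions form a set of first Baire category, apart from one possible exceptional class. This class consists of the solutions along which five or more bodies approach a metastable central configuration on arbitrarily small scales. We also show that it is empty unless three of the masses are of comparable size. For all other masses, a generic solution is therefore defined for all time. The proof combines the energy--capacity inequality, a regularization of binary collisions by magnetic monopoles, and an analysis of multiple collisions.
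\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the size of the set of solutions of the $N$-body problem that cease to exist in finite time. By von Zeipel's theorem, such a solution either ends in a collision or is unbounded. Solutions of the second kind, the noncollision singularities, were constructed in \cite{Xi,G,X,GHX,HX}. They are expected to be rare.

\begin{Conjecture}\label{Con}
For every $N$ and all positive masses, the initial conditions of singular solutions form a set of Lebesgue measure zero and of first Baire category.
\end{Conjecture}

The statement on measure opens Simon's list of problems \cite{Si}. Both statements are recalled by Huang and Xue \cite[Section 1.3]{HX}, and generic global existence is the first assertion of their conjecture on generic final motions. For collisions the answer is known.

\begin{Thm}[Saari \cite{S1}; see also \cite{FK}]\label{ThmSaari}
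The initial conditions of solutions that end in a collision form a null set.
\end{Thm}

Collisions are also of first category \cite{S2}. There are no other singularities for $N\le3$, by a theorem of Painlev\'e, and Saari \cite{S3} settled the case $N=4$. Recently Quaschner \cite{Q} proved, for any $N$, the improbability of the singularities whose unbounded subsystems have four bodies each and distinct asymptotic directions. These results rest on volume estimates. We use symplectic rigidity instead. It gives information on category only, but it puts no bound on the number of bodies that drive the singularity.

\subsection{The setting}
We give $(\R^3)^N$ the inner product $\langle q,\tilde q\rangle=\sum m_i\,q_i\cdot\tilde q_i$. Newton's equations are
$$\ddot q=\nabla U(q),\qquad U(q)=\sum_{i<j}\frac{m_im_j}{|q_i-q_j|}.$$
Let $\cM$ be the space of collision-free states $x=(q,\dot q)$, with its standard symplectic form $\omega_0$. The solution starting at $x$ is defined on a maximal interval $[0,T^+(x))$. A collision is \emph{multiple} if at least three bodies meet at one point.

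For a set $A$ of bodies, let $U_A$ be its own potential, and put
$$\Phi_A(\xi)=U_A(\xi)+\tfrac19|\xi|^2,\qquad \xi\in(\R^3)^A.$$
The critical points $a$ of $\Phi_A$ are the central configurations of $A$, normalized so that $|t|^{2/3}a$ is a solution.

\begin{Def}
A central configuration $a$ is a \emph{saddle} if $\Hess\Phi_A(a)$ has a negative eigenvalue. It is \emph{almost minimal} if there is $\gamma<1/72$ such that
$$\Phi_A(\xi)\ge\Phi_A(a)-\gamma|\xi-a|^2\quad\text{for all }\xi.$$
It is \emph{metastable} if it is neither a saddle nor almost minimal.
\end{Def}

\begin{Def}
Let $\cN_\delta$ be the open set of configurations in which some proper subset of the bodies has diameter less than $\delta$ and, after a translation and a dilation, lies at distance less than $\delta$ from one of its metastable central configurations. A singular solution is \emph{exceptional} if it meets $\cN_\delta$ for every $\delta>0$.
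\end{Def}

\subsection{The statements of the results}

\begin{Thm}\label{ThmMain}
For every $N$ and all positive masses, the states $x\in\cM$ with $T^+(x)<\infty$ whose solution is not exceptional form a set of first category.
\end{Thm}

\begin{Thm}\label{ThmCC}
\begin{enumerate}
\item No central configuration of at most four bodies is metastable.
\item For each $k\ge5$ there is $\eps>0$ such that $k$ bodies have no metastable central configuration if the third largest mass is at most $\eps$ times the largest.
\end{enumerate}
\end{Thm}

\begin{Cor}\label{CorMain}
\begin{enumerate}
\item For every $N$ and all positive masses, the singular solutions along which the diameter of every five bodies is bounded below have initial conditions in a set of first category.
\item For every $N$ there is $\eps_N>0$ with the following property. If $m_1\ge\dots\ge m_N>0$ and
\begin{equation}\label{EqMass}
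m_{j+2}\le\eps_N\,m_j\qquad\text{for }1\le j\le N-4,
\end{equation}
then the states whose solution is defined on all of $\R$ form a dense $G_\delta$ subset of $\cM$.
\end{enumerate}
\end{Cor}

Indeed, by Theorem \ref{ThmCC} the solutions in (1) are not exceptional, and under \eqref{EqMass} no solution is. For (2) we also use time reversal and the openness of the sets $\{T^+>T\}$. Condition \eqref{EqMass} is not needed for $N\le5$, because only proper subsets enter the definition of $\cN_\delta$.

\subsection{Backgrounds and implications}
The singularities of \cite{Xi,G,X,GHX,HX} involve close encounters of at most three bodies. Thus Corollary \ref{CorMain}(1) applies to all these mechanisms, including that of Gerver \cite{G}, in which the number of bodies is very large. Condition \eqref{EqMass} can fail only if three masses are comparable, and it leaves the ratios of the four smallest masses free.

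The idea of the proof is as follows. A solution that becomes very large in bounded time has very large potential. The region where $U$ is large and the energy is bounded has infinite volume, but it can be displaced from itself with small Hofer energy. So no Hamiltonian flow can carry a fixed ball into it.

The difficulty is that the Newtonian flow is not a diffeomorphism of the ball. Collision orbits may be dense, and a null set can cut a ball into symplectically small pieces. We treat three kinds of collisions in three ways.
\begin{enumerate}
\item Binary collisions, simultaneous or not, are resolved by giving each pair a small magnetic charge. This uses the system of McIntosh--Cisneros and Zwanziger \cite{MC,Z}, which has no collisions and retains the Runge--Lenz vector.
\item Collisions at saddles lie on submanifolds that are not coisotropic, and Hofer's geometry does not see them. Here we adapt Usher's local rigidity \cite{U} and Viterbo's notion of support \cite{V}.
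\item Near a multiple collision at almost minimal configurations, we find a triple collision by minimizing the action. Near a triple collision, three bodies leave the system at very high speed, and we use induction on $N$.
\end{enumerate}
The minimization is related to work on parabolic motions \cite{MV,PT}. The constant $1/72$ comes from Hardy's inequality, as does the spectral threshold in \cite{BS}. Fast ejection near triple collision goes back to McGehee \cite{McG}.

We do not prove Conjecture \ref{Con} in full. Our method says nothing about measure, and it does not control exceptional solutions. We do not know whether exceptional noncollision singularities exist. We also do not treat the planar problem, or the analogous conjecture of \cite{HX} for superhyperbolic orbits.

Section \ref{SPre} introduces the tools. In Section \ref{SMain} we prove Theorem \ref{ThmMain} from three propositions, which are established in Sections \ref{SSaddle} and \ref{SMin}. Theorem \ref{ThmCC} is proved in Section \ref{SCC}. Appendix \ref{AppBin} treats binary collisions, and Appendix \ref{AppThree} treats the three-body problem at zero energy.

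\section{Preliminaries}\label{SPre}

\subsection{The monopole system}
Let $\mu\in\R$. For $i<j$ put $x=q_i-q_j$, $r=|x|$ and $m_{ij}=m_im_j/(m_i+m_j)$. We add to the force on body $i$ the term
$$m_{ij}\Big(\mu^2\frac{x}{r^4}+\mu\frac{\dot x\times x}{r^3}\Big),$$
and to the force on body $j$ its opposite. We call the resulting system $(N_\mu)$ and its flow $\varphi^\mu_t$. It is Hamiltonian on $\cM$, with
$$H_\mu=\frac12|\dot q|^2-U+\sum_{i<j}\frac{m_{ij}\mu^2}{2|q_i-q_j|^2},\qquad\omega_\mu=\omega_0+\mu\mathcal B.$$
Here $\mathcal B$ is a closed two-form on the configuration space. It is a linear combination of the pullbacks of the area form of $S^2$ by the maps $x/r$.

For $\mu\ne0$ the energy bounds the velocities from above and the distances from below, so the flow is complete. The magnetic force is orthogonal to $x$, so the Lagrange--Jacobi identity keeps its form:
\begin{equation}\label{EqLJ}
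\tfrac{d^2}{dt^2}|q|^2=4H_\mu+2U.
\end{equation}
On a ball $B$ with compact closure in $\cM$, the form $\mathcal B$ is exact. Shifting the momenta by $\mu$ times a primitive gives symplectic embeddings $\iota_\mu:(B,\omega_0)\to(\cM,\omega_\mu)$, which tend to the inclusion as $\mu\to0$.

\begin{Def}
A \emph{limit solution} on $[0,b]$ from $x\in\cM$ is a path $q$ without multiple collisions which is a uniform limit of collision-free solutions $q^n$ of $(N_{\mu_n})$. We require that $\mu_n\to0$, that the initial states tend to $x$, and that $\int_0^bU(q^n)\,dt$ is bounded. The value $\mu_n=0$ is allowed.
\end{Def}

The $q^n$ are bounded in $H^1$ by conservation of energy. By Fatou's lemma the collision instants of $q$ form a closed null set. At all other instants the velocities converge, and $q$ solves Newton's equations.

\begin{Prop}\label{PropBin}
Let $q$ be a limit solution on $[0,b]$ from $x$. Let $\tilde q^n$ be maximal solutions of $(N_{\tilde\mu_n})$, with $\tilde\mu_n\to0$, whose initial states tend to $x$ and which do not end in a collision at a time $\le b$. Then $\tilde q^n$ is defined on $[0,b]$ for large $n$, $\tilde q^n\to q$ uniformly, and $U(\tilde q^n)\to U(q)$ in $L^1$.

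The same holds in the presence of additional forces that tend to zero uniformly as long as $|\tilde q^n-q|\le1$.
\end{Prop}

The proof is given in Appendix \ref{AppBin}. For Newtonian solutions, continuity through simultaneous binary collisions goes back to Sim\'o and Lacomba \cite{SL}.

Let $D_b$ be the set of states from which there is a limit solution on $[0,b]$ that is collision-free at time $b$. This solution is unique by the proposition. We denote its final state by $\psi_b(x)$.

\begin{Cor}\label{CorPsi}
The set $D_b$ is open, and $\psi_b$ is a homeomorphism onto an open set. As $0\ne\mu\to0$, we have $\varphi^\mu_b\to\psi_b$ and $(\varphi_b^\mu)^{-1}\to\psi_b^{-1}$ locally uniformly. For almost every $x\in D_b$ we have $T^+(x)>b$ and $\psi_b(x)=\varphi^0_b(x)$.
\end{Cor}

\begin{proof}
Let $x\in D_b$, with limit solution $q$. For $(x',\mu)$ near $(x,0)$ with $\mu\neq0$, Proposition \ref{PropBin} shows that the solution from $x'$ is uniformly close to $q$, has bounded $\int U$, and ends near $\psi_b(x)$. Letting $\mu\to0$ along a subsequence gives a limit solution from $x'$. This proves openness, continuity and convergence.

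Time reversal changes $\mu$ to $-\mu$ and gives the same statements for the inverse. The last assertion follows from Theorem \ref{ThmSaari} and Proposition \ref{PropBin}, applied to a constant sequence.
\end{proof}

\subsection{The blowup coordinates}
Fix a partition of the bodies into clusters. We write $q=(c,u)$, where $c$ lists the mass centers of the clusters and $u$ lists the positions relative to them. Then $U=U_0(u)+W(c,u)$, where $U_0$ is the sum of the potentials of the clusters. Near a point $(c,0)$ with distinct centers, $W$ is analytic and $F:=\nabla_uW=O(|u|)$.

Put $\Phi=U_0+\frac19|\cdot|^2$. For $t<0$ set
$$t=-\rho^3=-e^{-\tau},\qquad u=\rho^2\xi,\qquad\text{so that}\quad\dot u=\rho^{-1}(\xi'-\tfrac23\xi),$$
where the prime is $d/d\tau$. Newton's equations become
\begin{equation}\label{EqBlow}
\begin{aligned}
&\xi''=\tfrac13\xi'+\nabla\Phi(\xi)+\rho^4F(c,\rho^2\xi),\\
&c'=\rho^3\dot c,\qquad(\dot c)'=\rho^3\nabla_cW(c,\rho^2\xi),\qquad\rho'=-\tfrac13\rho .
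\end{aligned}
\end{equation}
This is an analytic autonomous system in $(\xi,\xi',c,\dot c,\rho)$. Its rest points are the points $(a,0,c,\dot c,0)$, where $a$ consists of one central configuration for each cluster.

\begin{Prop}\label{PropAsym}
Let $q$ be a continuous path on $[t_0,0]$ with $\int(|\dot q|^2+U)\,dt<\infty$. Suppose that it is a limit solution on each $[t_0,t]$ with $t<0$, and that it has a multiple collision at $0$. Then $q$ is collision-free for $t<0$ close to $0$. For the partition defined by $q(0)$, it converges to a rest point of \eqref{EqBlow}.
\end{Prop}

The last step of the proof follows Haraux--Jendoubi \cite{HJ} and Wang--Yu \cite{WY}, who proved convergence for classical collision solutions.

\begin{proof}
We may assume that distinct clusters stay apart. By Theorem \ref{ThmSaari} and Proposition \ref{PropBin}, $q$ is on each $[t_0,t]$ a limit of Newtonian solutions, with $U$ converging in $L^1$ and hence $\dot q$ in $L^2$. So the identities below hold in integrated form across binary collisions.

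The energy $h=\frac12|\dot u|^2-U_0$ satisfies $\dot h=\langle F,\dot u\rangle$, so it is bounded. For $I=|u|^2$, which is positive for $t<0$, we get
$$\ddot I=|\dot u|^2+2h+2\langle u,F\rangle\ge\frac{\dot I^2}{4I}-C,\qquad\frac{d^2}{dt^2}I^{3/4}\ge-CI^{-1/4}.$$
The right side is integrable, since $I^{-1/2}\le CU_0$. Thus $\frac d{dt}I^{3/4}$ is bounded below. It follows that $I^{3/4}\le C|t|$, so $\xi$ is bounded.

Put $G=\frac12|\xi'|^2-\Phi(\xi)$. Then
$$G=\tfrac13\big((|\xi|^2)'-|\xi|^2\big)+\rho^2h,\qquad G'\ge\tfrac16|\xi'|^2-Ce^{-4\tau}.$$
The first relation bounds the averages of $G$ over unit intervals. The second then shows that $G$ converges and that $\xi'\in L^2$.

Hence the oscillation of $\xi$ on unit intervals tends to zero. Each late unit interval contains an instant at which $|\xi'|\le1$, and so $\Phi(\xi)\le C$. Therefore $\xi$ eventually stays in a compact collision-free set. Now $\xi'$ and $\xi''$ are bounded, so $\xi'\to0$. It follows that $\nabla\Phi(\xi)\to0$ and that $\Phi(\xi)$ has a limit $\Phi_\infty$.

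Let $Z=|\xi'|+|\nabla\Phi(\xi)|+e^{-2\tau}$ and $\tilde G=G+\eps\langle\xi',\nabla\Phi(\xi)\rangle-C_1e^{-4\tau}$. For $\eps$ small and $C_1$ large, we have $\tilde G'\ge Z^2/C$. Near the compact limit set of $\xi$, the \L ojasiewicz inequality gives $|\Phi-\Phi_\infty|^\theta\le C|\nabla\Phi|$ for some $\theta\in[\frac12,1)$. Hence $(\tilde G(\infty)-\tilde G)^\theta\le CZ$, and
$$-\frac d{d\tau}\big(\tilde G(\infty)-\tilde G\big)^{1-\theta}\ge Z/C.$$
So $\xi'$ is integrable and $\xi$ converges. Finally, $c$ and $\dot c$ converge because $\ddot c$ is bounded.
\end{proof}

\subsection{Removable sets}
For a symplectic manifold $V$ without boundary, let $\Ham(V)$ be the group of time-one maps of compactly supported Hamiltonians. Hofer's norm $\|f\|$ is the infimum of $\sup H-\inf H$ over those $H$ that generate $f$. It defines a bi-invariant metric. We use three standard facts.
\begin{itemize}
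\item[(H1)] In any symplectic manifold, if $f$ displaces a symplectically embedded closed ball of radius $r$ from itself, then $\|f\|\ge\pi r^2/2$ \cite[Theorem 1.1]{LM}.
\item[(H2)] If $\theta$ displaces a set containing the supports of $f$ and $g$, then $\|[f,g]\|\le4\|\theta\|$ \cite{EP}.
\item[(H3)] For open sets $V_i$, the groups $\Ham(V_i)$ generate $\Ham(\bigcup V_i)$ \cite{B}.
\end{itemize}

\begin{Def}
A compact set $C\subset(\cM,\omega_0)$ is \emph{removable} if every open neighborhood $V$ of every point $x\in C$ contains a compact neighborhood $V_0$ of $x$ with the following property: there are $\chi\in\Ham(V)$ of arbitrarily small norm with $\chi(V_0)\cap C=\emptyset$.
\end{Def}

The first two parts of the next lemma are variants of results in \cite{U}.

\begin{Lm}\label{LmRem}
\begin{enumerate}
\item A compact subset $C$ of a nowhere coisotropic $C^2$ submanifold is removable.
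\item If $C\subset\psi_b(D_b)$ is removable, then so is $\psi_b^{-1}(C)$.
\item Let $K$ be a closed subset of an open ball $B\subset\cM$, covered by countably many removable sets. Then $\Ham(B\setminus K)$ is dense in $\Ham(B)$.
\end{enumerate}
\end{Lm}

\begin{proof}
(1) Near $x$ there is a $C^2$ function $f$ that vanishes on the submanifold and whose Hamiltonian vector $X_f(x)$ is not tangent to it. Let $\beta$ be a cutoff function with small support in $V$, equal to $1$ near $x$. For a small fixed time, the flow of $\beta X_f$ moves $C$ off $x$, hence off a compact neighborhood $V_0$ of $x$.

On $\{f=0\}$ this flow agrees with that of the Hamiltonian $\eps\beta\sin(f/\eps)$, whose size is $O(\eps)$. We take the inverse map, after smoothing the Hamiltonian in the $C^2$ topology.

(2) Compose $\varphi_b^\mu$ with the embedding $\iota_\mu$ at $x$ and with the inverse of the one at $y=\psi_b(x)$. This gives maps $\Theta_\mu$ that preserve $\omega_0$, with $\Theta_\mu\to\psi_b$ near $x$ and $\Theta_\mu^{-1}\to\psi_b^{-1}$ near $y$.

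Choose a small neighborhood $V'$ of $y$ with compact closure in $\psi_b(V\cap D_b)$. Take $V_0'$ and $\chi\in\Ham(V')$ as in the definition. For small $\mu$, the map $\Theta_\mu^{-1}\chi\Theta_\mu$ lies in $\Ham(V)$ and has norm at most $\|\chi\|$. By uniform convergence it moves $\psi_b^{-1}(V_0')$ off $\psi_b^{-1}(C)$.

(3) The closure $\mathcal G$ of $\Ham(B\setminus K)$ is a subgroup. Let $\Omega$ be the union of the open sets $V\subset B$ with $\Ham(V)\subset\mathcal G$. By (H3), $\Ham(\Omega)\subset\mathcal G$.

Suppose that $K'=B\setminus\Omega\subset K$ is not empty. By Baire's theorem there are $x\in K'$, a neighborhood $V\subset B$ of $x$, and a removable set $C\supset K'\cap V$. Take $V_0$ and $\chi$ as in the definition. For $f\in\Ham(\operatorname{int}V_0)$, the map $\chi f\chi^{-1}$ lies in $\Ham(\Omega)$ and is within $2\|\chi\|$ of $f$. Hence $f\in\mathcal G$. This gives $x\in\Omega$, a contradiction.
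\end{proof}

\section{The displacement argument and proof of Theorem \ref{ThmMain}}\label{SMain}

\subsection{The key propositions}
Let $\cS$ be the set of states whose solution ends in a collision and converges to a rest point of \eqref{EqBlow} at which some cluster forms a saddle. A \emph{Lagrange collision} is a collision of exactly three bodies with equilateral limit configuration, all other bodies staying apart.

\begin{Prop}\label{PropSaddle}
The set $\cS$ is covered by countably many removable sets.
\end{Prop}

In the next two statements, $O\subset\cM$ is open and forward invariant under the Newtonian flow.

\begin{Prop}\label{PropMin}
Suppose that a solution of finite action starts in $O$ and ends in a multiple collision at which all limit configurations are almost minimal. Then some solution starting in $O$ ends in a Lagrange collision.
\end{Prop}

\begin{Prop}\label{PropEject}
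Let $N\ge4$, and suppose that a solution starting in $O$ ends in a Lagrange collision. Then there is a nonempty open set $G$ of states of the other $N-3$ bodies with the following property.

For $z\in G$ and $t_1<T^+(z)$, there is a sequence of solutions that start in $O$ and exist on $[0,t_1]$. Along them, the other $N-3$ bodies converge uniformly to the solution of the $(N-3)$-body problem starting at $z$.
\end{Prop}

We also need the following estimate.

\begin{Lm}\label{LmDisp}
For every $\mu$ and $k>0$, each compact subset of $\{H_\mu\le k\le U\}$ is displaced by an element of $\Ham(\cM,\omega_\mu)$ of norm at most $Ck^{-1/2}$. The constant depends only on the masses.
\end{Lm}

\begin{proof}
We first show that $|\nabla U|\ge2c_1U^2$ for some $c_1>0$. Otherwise, by homogeneity, there are configurations with smallest distance $1$ along which $\nabla U\to0$. The bodies at bounded distance from a closest pair then subconverge, after translation, to an equilibrium. This contradicts $\langle q,\nabla U\rangle=-U$.

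The function $f=U^{-1/2}$ depends only on $q$. For every $\omega_\mu$ its flow is therefore $(q,\dot q)\mapsto(q,\dot q-s\nabla f)$, and $|\nabla f|\ge c_1U^{1/2}$. On the given set we have $|\dot q|\le2U^{1/2}$, so the set is displaced at time $s=5/c_1$. It remains to cut $f$ off outside a neighborhood, contained in $\{U>k/2\}$, of the compact set swept out.
\end{proof}

\subsection{Proof of Theorem \ref{ThmMain}}
Let $S=S(T,\delta)$ be the set of states with $T^+\le T$ whose solution avoids $\cN_\delta$. It is closed and forward invariant. It suffices to prove that $S$ has empty interior for all $T,\delta>0$.

We use induction on $N$. For $N\le3$ the claim follows from Painlev\'e's theorem and Theorem \ref{ThmSaari}. Let $N\ge4$, and suppose that $S$ has interior points. Let $O$ be the set of those with nonzero angular momentum about the mass center. It is nonempty, open and forward invariant.

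\medskip
{\bf Step 1.} {\it Passing through binary collisions.}

Suppose that $O\cap D_b\ne\emptyset$. By Corollary \ref{CorPsi}, almost every point of this open set has $T^+>b$. Thus $b<T$. Moreover, $\psi_b$ maps almost every such point into $S$ and preserves its angular momentum. Since $S$ is closed and $\psi_b$ is continuous and open, we get $\psi_b(O\cap D_b)\subset O$.

\medskip
{\bf Step 2.} {\it Only collisions at saddles remain.}

Let the solution from $y\in O$ have finite action and end in a multiple collision. We claim that $y\in\cS$.

By Proposition \ref{PropAsym} the solution converges to a rest point. The collision is not total, since the angular momentum would then be $O(\rho)$ and hence zero. No limit configuration is metastable, since the solution avoids $\cN_\delta$. So if $y\notin\cS$, all limit configurations are almost minimal, and Propositions \ref{PropMin} and \ref{PropEject} apply.

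By induction we can choose $z\in G$ such that either $T^+(z)>T$ or the solution from $z$ meets the set $\cN_\delta$ of the $N-3$ bodies. Then some solution starting in $O$ lives beyond $T$ or meets $\cN_\delta$. This contradicts $O\subset S$.

\medskip
{\bf Step 3.} {\it The states that do not go far.}

Fix an open ball $B$ with compact closure in $O$, and put $T'=T+2$. For $R>0$, let $K$ be the set of $x\in B$ for which there are $x_n\to x$ and $0\ne\mu_n\to0$ such that the solutions $q^n$ of $(N_{\mu_n})$ from $x_n$ satisfy $|q^n(T')|\le R$. This set is closed in $B$.

Let $x\in K$. Integrating \eqref{EqLJ} twice bounds $\int_0^{T'}(T'-t)U(q^n)\,dt$. So the $q^n$ are bounded in $H^1[0,T+1]$, and a subsequence converges uniformly to a path $q$ of finite action.

This path has a multiple collision. Otherwise $x\in D_b$ for some $b>T$, against Step 1. Let $t_1$ be the first instant of multiple collision. By Proposition \ref{PropAsym}, $q$ is collision-free on $[b,t_1)$ for some rational $b<t_1$. By Steps 1 and 2, $\psi_b(x)\in\cS$.

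Thus $K\subset\bigcup_{b\in\mathbb Q}\psi_b^{-1}(\cS)$. Compact subsets of removable sets are removable. By Proposition \ref{PropSaddle} and Lemma \ref{LmRem}, we conclude that
\begin{equation}\label{EqDense}
\Ham(B\setminus K)\text{ is dense in }\Ham(B).
\end{equation}

\medskip
{\bf Step 4.} {\it The states that go far.}

Let $A\subset B\setminus K$ be compact. For small $\mu\ne0$, every solution of $(N_\mu)$ starting in $\iota_\mu(A)$ has $I:=|q|^2>R^2$ at time $T'$.

The energies are bounded independently of $R$, so \eqref{EqLJ} gives $\ddot I\ge-C$. For large $R$ this implies $\dot I(T')\ge I(T')/(2T')$. Hence $|\dot q(T')|\ge R/(4T')$ and $U(q(T'))\ge R^2/C$.

We apply Lemma \ref{LmDisp} to $\varphi^\mu_{T'}(\iota_\mu(A))$ and conjugate by the symplectomorphism $\varphi^\mu_{T'}$. We find that $\iota_\mu(A)$ is displaced in $(\cM,\omega_\mu)$ by a map of norm at most $C/R$. Here $C$ does not depend on $R$, $A$ or $\mu$.

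\medskip
{\bf Step 5.} {\it The contradiction.}

Fix $f_0,g_0\in\Ham(B)$ that do not commute. Their commutator displaces a ball of some radius $r_0>0$.

Given $R$, use \eqref{EqDense} to choose $f,g\in\Ham(B\setminus K)$ within $1/R$ of $f_0$ and $g_0$. Let $A$ be the union of their supports, and take $\mu$ as in Step 4. Transport all four maps to $(\cM,\omega_\mu)$ by $\iota_\mu$. Then (H1) and (H2) give
$$\frac{\pi r_0^2}2\le\|[f_0,g_0]\|\le\|[f,g]\|+\frac4R\le\frac{4C+4}R .$$
This is false for large $R$. The theorem is proved. \qed

\section{Collisions at saddles}\label{SSaddle}

\subsection{Proof of Proposition \ref{PropSaddle}}
Fix a partition, and let $n$ and $n'$ be the dimensions of the variables $u$ and $c$. Let $P$ be a rest point of \eqref{EqBlow} at which $\Hess\Phi$ has $n_-\ge1$ negative and $n_+$ positive eigenvalues.

The eigenvalues of \eqref{EqBlow} at $P$ are $-\frac13$ for the variable $\rho$, zero for $(c,\dot c)$, and the roots of
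$$\lambda^2-\tfrac13\lambda=h,\qquad h\in\operatorname{spec}\Hess\Phi .$$
The two roots add up to $\frac13$. One is negative if $h>0$, and both have positive real part if $h<0$. Choose $\eps>0$ so that all nonzero real parts have modulus greater than $3\eps$.

Let $\cW$ be a local center-stable manifold of class $C^2$ at $P$. It contains every forward orbit that stays in a small neighborhood $V_P$ of $P$. If $V_P$ is small, the distance between two such orbits grows at most like $Ce^{\eps(\tau-\tau_0)}$, and so do the vectors tangent to $\cW$ along them. The slices $\cW_\rho$, on which $\rho$ is constant, have dimension $n-n_-+2n'$. For $\rho>0$ we regard them as submanifolds of $\cM$.

Countably many $V_P$ cover all rest points with $n_-\ge1$. Hence each solution starting in $\cS$ passes through one of countably many slices $\cW_\rho$, with $\rho$ small and rational, and stays in $V_P$ afterwards. We shall show that at the point of passage
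\begin{equation}\label{EqT}
X_H\notin T\cW_\rho,\quad\text{and}\quad\mathcal T=T\cW_\rho\oplus\R X_H\ \text{ is not coisotropic},
\end{equation}
where $H=H_0$. Both conditions are open and are preserved by the flow. So $\cS$ is covered by countably many nowhere coisotropic $C^2$ submanifolds, and Lemma \ref{LmRem}(1) finishes the proof.

Consider the Jacobi fields $Y=(\delta\xi,\delta\xi',\delta c,\delta\dot c)$ along the solution, with $\delta\rho=0$. Let $\cJ_\beta$ be the space of those that are $O(e^{\beta\tau})$. The coefficients of the variational equation converge to their values at the limit rest point. We may assume that the eigenvalues there are within $\eps/2$ of those at $P$. Perron's theorem on asymptotically constant linear systems \cite[Chapter X]{Ha} then gives
$$\dim\cJ_{-2\eps}=n_+,\quad\cJ_\eps=T\cW_\rho,\quad\dim\cJ_{\frac13-2\eps}=\dim\cJ_\eps+2n_-,\quad\dim\cJ_{\frac13+\eps}=6N-n_+.$$
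The field $X_H$ has $\delta\xi=\rho^{-3}(\xi'-\frac23\xi)$. It grows like $e^\tau$, so it lies in none of these spaces.

For $Y\in\cJ_{1/3+\eps}$, the component $(\delta c,\delta\dot c)$ has a limit $\pi Y$. The symplectic form
$$\omega_0=\rho\,d\xi'\wedge d\xi+d\dot c\wedge dc$$
is constant on pairs of Jacobi fields. Letting $\tau\to\infty$, we obtain
\begin{equation}\label{EqPair}
\omega_0(Y,\tilde Y)=\omega_0(\pi Y,\pi\tilde Y)\quad\text{on }\ \cJ_{-2\eps}\times\cJ_{\frac13+\eps}\ \text{ and on }\ \cJ_\eps\times\cJ_{\frac13-2\eps}.
\end{equation}

Since $\pi=0$ on $\cJ_{-2\eps}$, the dimensions show that its symplectic orthogonal is exactly $\cJ_{1/3+\eps}$. This space does not contain $X_H$. Thus $dH\ne0$ on $\cJ_{-2\eps}$.

The space $T\cW_\rho$ is a graph of small slope over a space containing the $(c,\dot c)$-directions. On it, $\pi Y$ differs from the initial value of $(\delta c,\delta\dot c)$ by $O(\rho^3|Y|)$. So $\pi$ is onto. Together with the previous paragraph, this shows that $(\pi,dH):\cJ_\eps\to\R^{2n'+1}$ is onto.

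Take $Y\in\cJ_{1/3-2\eps}\setminus\cJ_\eps$. After subtracting an element of $\cJ_\eps$, we may assume that $\pi Y=0$ and $dH(Y)=0$. By \eqref{EqPair}, $Y$ is symplectically orthogonal to $\mathcal T$. By the growth rates, $Y\notin\mathcal T$. This proves \eqref{EqT}. \qed

\subsection{The boundary values}
The same description gives a lemma that we need in the next section.

\begin{Lm}\label{LmNull}
Fix $t_0<0$ and a partition. Consider the solutions that start in $\cS$ at time $t_0$ and collide at time $0$ with this partition. Their boundary values $(q(t_0),c(0))$ form a null set in $\R^{n+2n'}$.
\end{Lm}

\begin{proof}
On the set of points of $\cW_\rho$ whose orbits stay in $V_P$, the limit of $c$ is a Lipschitz function. Indeed, orbits separate at most like $e^{\eps\tau}$, while $c'$ carries the factor $e^{-\tau}$. The position $q(t_0)$ is a smooth function where it is defined. So the boundary values lie in countably many Lipschitz images of sets of dimension $n-n_-+2n'<n+2n'$.
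\end{proof}

\section{Excluding the almost minimal collisions}\label{SMin}

\subsection{Proof of Proposition \ref{PropMin}}
Let $q^0=(c^0,u^0)$ be the given solution, with collision at time $0$ and limit configuration $a$.

\medskip
{\bf Step 1.} {\it The end of the solution is a minimizer.}

Put $\Delta(\xi,\zeta)=U_0(\xi)-U_0(\zeta)-\langle\nabla U_0(\zeta),\xi-\zeta\rangle$. By hypothesis,
$$\Delta(\xi,a)\ge-(\tfrac19+\gamma)|\xi-a|^2,\qquad\tfrac19+\gamma<\tfrac18 .$$
Fix $\gamma'$ strictly between $\frac19+\gamma$ and $\frac18$. For $\zeta$ near $a$ we then have $\Delta(\xi,\zeta)\ge-\gamma'|\xi-\zeta|^2$ for all $\xi$. On a small ball about $a$, this follows from $\Hess U_0\ge-2\gamma'$. Outside that ball, it follows from $\Delta(\xi,\zeta)-\Delta(\xi,a)=o(1)(1+|\xi-a|)$ as $\zeta\to a$.

Let $\mathcal A=\int_{t_0}^0(\frac12|\dot q|^2+U)\,dt$, with $|t_0|$ small. Let $q=q^0+d$ with $d\in H^1_0$, and suppose first that $q$ stays in a fixed ball about $q^0(0)$ on which $W$ is smooth.

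The first variation vanishes. The integration by parts is justified by $d=O(|t|^{1/2})$, $\dot q^0=O(|t|^{-1/3})$ and $\ddot q^0=O(|t|^{-4/3})$. By homogeneity of $U_0$,
$$\mathcal A(q)-\mathcal A(q^0)\ge\int_{t_0}^0\Big(\frac12|\dot d|^2-\gamma'\frac{|d|^2}{t^2}-C|d|^2\Big)dt.$$
By Hardy's inequality $\int|d|^2/t^2\le4\int|\dot d|^2$, this is positive for $d\neq0$ when $|t_0|$ is small. A path that leaves the ball has action at least $1/(C|t_0|)$, which exceeds $\mathcal A(q^0)$. So $q^0$ is the unique minimizer with its endpoints.

\medskip
{\bf Step 2.} {\it Moving the endpoints.}

Choose an internal configuration $\bar u$ in which three bodies of one cluster coincide, with no other coincidence inside any cluster. After a rotation, no nonzero difference $\bar u_i-\bar u_j$ within a cluster is parallel to $a_i-a_j$. We take $|t_0|$ so small that the direction of $q^0_i-q^0_j$ stays close to that of $a_i-a_j$.

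Let $\bar u_k\to\bar u$ have the same coincidences. Let $c_k\to c^0(0)$ and $y_k\to q^0(t_0)$, and put $z_k=(c_k,\bar u_k/k)$. We choose these so that $(y_k,z_k)$ avoids the null set of Lemma \ref{LmNull}, for the partition consisting of our triple and single bodies. The paths
$$q^0(t)+\Big(1-\frac t{t_0}\Big)\big(z_k-q^0(0)\big)+\frac t{t_0}\big(y_k-q^0(t_0)\big)$$
join $y_k$ to $z_k$, and their mutual distances are at least $|t|^{2/3}/C$. By dominated convergence, their actions tend to $\mathcal A(q^0)$.

Let $q^k$ minimize $\mathcal A$ from $y_k$ to $z_k$. By lower semicontinuity and Step 1, $q^k\to q^0$ uniformly. Marchal's theorem \cite{Ma,Ch,FT} says that a minimizer with fixed endpoints has no collision at interior times. So $q^k$ is a Newtonian solution on $[t_0,0)$.

Uniform convergence and the equations of motion imply that its state at $t_0$ tends to that of $q^0$. So this state lies in $O$ for large $k$. By Proposition \ref{PropAsym} the colliding triple has a limit central configuration, and by our choice of endpoints it is not a saddle. The Euler configurations are saddles, so it is equilateral. \qed

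\subsection{Proof of Proposition \ref{PropEject}}
We use the following statement, which is proved in Appendix \ref{AppThree}.

\begin{Prop}\label{PropThree}
Let $a$ be an equilateral central configuration of any three positive masses. There is a solution $Y$ of the three-body problem on $\R$, with binary collisions regularized and mass center at the origin, such that:
\begin{enumerate}
\item $(\xi,\xi')\to(a,0)$ as $t\to-\infty$;
\item as $t\to+\infty$, the Kepler energy of one pair tends to a limit $-2e<0$, and the velocities of its mass center and of the third body tend to distinct nonzero limits $b_1,b_2$.
\end{enumerate}
\end{Prop}

{\bf Step 1.} {\it Reaching the unstable manifold.}

The Lagrange collision converges to a rest point $P=(a,0,c^0,\dot c^0,0)$. Let $M$ be the mass of the triple. Then
$$\Phi=\sum m_im_j\Big(\frac1{r_{ij}}+\frac{r_{ij}^2}{9M}\Big)$$
has positive definite Hessian in the three distances. So the kernel of $\Hess\Phi(a)$ is the tangent space of $SO(3)a$, and the rest points near $P$ form a center manifold.

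By the Shoshitaishvili--Palmer theorem \cite{P}, the flow near $P$ is topologically conjugate to $(s,u,\zeta)\mapsto(e^{-\tau}s,e^\tau u,\zeta)$, where $\zeta$ parametrizes the rest points. The points with $\rho>0$ that represent states in $O$ form an open forward invariant set. This set contains a point $(s_0,0,\zeta(P))$.

Following the points $(s_0,e^{-\tau}u,\zeta)$ for time $\tau$, we see that its closure contains the local unstable manifold of every rest point $(Ra,0,c,\dot c,0)$ near $P$, where $R\in SO(3)$. Let $G$ be the set of states of the other bodies that occur in a small neighborhood of $(c^0,\dot c^0)$.

Fix $z\in G$ and a corresponding $(c,\dot c)$. Let $p$ be the position of the triple and let $p_j$ be the other positions. Replace $Y$ by $RY$, with $R$ near the identity, so that no $b_k$ is parallel to any $p-p_j$. Then there is $\sigma>0$ with
\begin{equation}\label{EqMiss}
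|b_1-b_2|\ge4\sigma,\qquad|p+sb_k-p_j|\ge4\sigma(1+s)\quad\text{for }s\ge0.
\end{equation}

After rescaling $Y$, its part $t\le-1$ lies in the local unstable manifold. We obtain solutions starting in $O$ at times $-\rho^3$, with $\rho\to0$, such that the initial state of $s\mapsto\rho^{-2}u(\rho^3s)$ tends to the state of $Y$ at $-1$. Their external states tend to $(c,\dot c)$. By Theorem \ref{ThmSaari} we may assume that none of them ends in a collision.

In the rescaled variables the tidal force tends to zero. Moreover, $Y$ is a limit solution on every $[-1,L]$, being a limit of nearby collision-free solutions. By Proposition \ref{PropBin}, the rescaled triple converges to $Y$ on $[-1,L]$.

\medskip
{\bf Step 2.} {\it The escape.}

Let $c_1$ be the mass center of the pair, $c_2$ the position of the third body, and $x$ and $E$ the relative position and Kepler energy of the pair. Let $Z$ be the $(N-3)$-body solution from $z$. Take $\nu\in(0,\sigma)$ small compared with the mutual distances of $Z$ on $[0,t_1]$.

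For a large collision-free instant $L$ of $Y$, and then for small $\rho$, we have at time $t_L=L\rho^3$
$$|\rho\,\dot c_k-b_k|<\frac\nu2,\qquad\Big|c_k-p_\rho-\frac{t_L}\rho b_k\Big|<\frac{\nu t_L}{2\rho},\qquad\rho^2E<-\frac{3e}2,$$
where $p_\rho\to p$. Consider the longest subsequent part of $[t_L,t_1]$ on which the solution exists and satisfies:
\begin{itemize}
\item $|\rho\,\dot c_k-b_k|\le\nu$ for $k=1,2$;
\item $\rho^2E\le-e$;
\item the state of the other bodies is within $\nu$ of that of $Z$.
\end{itemize}

On this interval $|x|\le C\rho^2\le Ct/(L\rho)$ and $|x||\dot x|\le C\rho$. By \eqref{EqMiss}, the pair and the third body are at least $\sigma t/\rho$ apart. Both are at least $\sigma(1+t/\rho)$ away from the other bodies. Hence
$$\rho\int|\ddot c_k|\,dt\le C\rho\int_{t_L}^\infty\frac{\rho^2}{t^2}\,dt=\frac CL,\qquad\rho^2\int|\dot E|\,dt\le C\rho^3\int_{t_L}^\infty\frac{\rho^3}{t^3}\,dt\le\frac C{L^2},$$
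with $C$ independent of $L$ and $\rho$. The force of the triple on the other bodies has time integral $O(\rho)$. By Gronwall's inequality, they deviate from $Z$ by $o(1)$.

So for large $L$ and small $\rho$, none of the three bounds is attained. The solution stays bounded and does not end in a collision. By von Zeipel's theorem it exists up to time $t_1$, and the proposition follows. \qed

\section{Central configurations and proof of Theorem \ref{ThmCC}}\label{SCC}

Put $\lambda=\frac29$. For a central configuration $a$, write $a_{ij}=a_i-a_j$ and $r_{ij}=|a_{ij}|$, and let
$$Q(d)=\sum_{i<j}\frac{m_im_j}{r_{ij}^3}|d_i-d_j|^2 .$$
Convexity of $s\mapsto s^{-1/2}$ gives $\Phi(a+d)-\Phi(a)\ge\frac12(\lambda|d|^2-Q(d))$. So $a$ is almost minimal if the largest eigenvalue of $Q$ is less than $\frac14$. Note that $\lambda<\frac14$.

\subsection{At most four bodies}
Suppose that $a$ is planar and is not a saddle. On variations normal to its plane, the Hessian of $\Phi$ is $\lambda|d|^2-Q(d)$. Hence $Q\le\lambda|\cdot|^2$.

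Suppose that $a$ consists of four bodies and is not planar. Its three coordinate vectors are eigenvectors of the scalar form $Q$ with eigenvalue $\lambda$. Together with the constants they span $\R^4$. Again $Q\le\lambda|\cdot|^2$. This proves (1).

\subsection{At most two dominant masses}
Consider a sequence of central configurations of $k$ bodies, none of them a saddle, with $1=m_1\ge\dots\ge m_k$ and $m_3\to0$. It suffices to show that $Q\le(\lambda+o(1))|\cdot|^2$ along a subsequence. We pass to a subsequence on which all ratios below converge in $[0,\infty]$. A body is \emph{light} if its mass tends to zero, and \emph{heavy} otherwise.

For a set $\mathcal C$ of bodies, of total mass $m_{\mathcal C}$, put
$$\Psi_{\mathcal C}(y)=\frac\lambda2|y|^2+\sum_{l\notin\mathcal C}\frac{m_l}{|y-a_l|}.$$
The equations of a central configuration give, for every $z\in\R^3$,
\begin{equation}\label{EqVir}
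\sum_{j<l\text{ in }\mathcal C}m_jm_l\frac{(z\cdot a_{jl})^2}{r_{jl}^3}=\sum_{j<l\text{ in }\mathcal C}\frac{m_jm_l}{m_{\mathcal C}}(z\cdot a_{jl})\;z\cdot\big(\nabla\Psi_{\mathcal C}(a_j)-\nabla\Psi_{\mathcal C}(a_l)\big).
\end{equation}

\medskip
{\bf Step 1.} {\it The numbers $m_i/r_{ij}^3$ are bounded.}

Otherwise let $i$ be the smallest index for which this fails, and let $\mathcal C=\{j:r_{ij}=o(m_i^{1/3})\}$, with $i$ included. For $l\notin\mathcal C$ we have $r_{il}\gg\operatorname{diam}\mathcal C$, and $m_l/r_{il}^3$ is bounded. So $\Hess\Psi_{\mathcal C}$ is bounded on the convex hull of $\mathcal C$.

Summing \eqref{EqVir} over an orthonormal basis gives $\sum m_jm_l/r_{jl}\le Cm_i^{-1}\sum m_jm_lr_{jl}^2$. This contradicts $r_{jl}^3=o(m_i)$.

\medskip
{\bf Step 2.} {\it The limit.}

By Step 1, the acceleration caused by body $l$ is $O(m_l^{1/3})$. So the configurations are bounded, and the heavy bodies converge to a central configuration. Each light body converges to a critical point $e$ of
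$$\Psi(y)=\frac\lambda2|y|^2+\sum_{l\text{ heavy}}\frac{m_l}{|y-a_l|},$$
where we use the limiting masses and positions.

Put $K(e)=\sum_{\text{heavy}}m_l|e-a_l|^{-3}$. There are at most two heavy bodies, so some unit vector $z$ is orthogonal to all $e-a_l$. It satisfies $\Hess\Psi(e)z=(\lambda-K(e))z$.

We claim that $K(e)\ge\lambda$. Let $M$ be the heavy mass and put $w_l=m_l(|e-a_l|^{-3}-\lambda/M)$. Then $\sum w_l(e-a_l)=0$ and $\sum w_l=K(e)-\lambda$. There are three cases.
\begin{itemize}
\item If the vectors $e-a_l$ are independent, all $w_l$ vanish.
\item If $e$ lies between two heavy bodies, both $w_l$ are positive, since $r_{12}^{-3}=\lambda/M$.
\item If $e$ lies elsewhere on their line, the $w_l$ have opposite signs. That of the nearer body is positive and has the larger modulus.
\end{itemize}
This proves the claim.

\medskip
{\bf Step 3.} {\it For light bodies $i\ne j$ we have $m_i/r_{ij}^3\to0$.}

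Otherwise let $i$ be the smallest light index for which this fails. Put $\ell=m_i^{1/3}$ and $\mathcal C=\{j:r_{ij}=O(\ell)\}$. Let $e=\lim a_i$, and take $z$ as in Step 2.

By the choice of $i$, it is the smallest index in $\mathcal C$, and $m_l/r_{il}^3\to0$ for all light $l\notin\mathcal C$. So $\Hess\Psi_{\mathcal C}=\Hess\Psi(e)+o(1)$ on the convex hull of $\mathcal C$. Let $j$ be the second smallest index in $\mathcal C$. Since $K(e)\ge\lambda$, equation \eqref{EqVir} shows that its own left side is $o(m_j\ell^2)$.

Let $\mathcal C'=\{l:r_{jl}=o(\ell)\}$, with $j$ included. By Step 1, $i\notin\mathcal C'$. The second variation of $\Phi$ under the translation of $\mathcal C'$ by $z$ is
$$\sum_{l\in\mathcal C'}m_l\Hess\Psi_{\mathcal C}(a_l)(z,z)+\sum_{l\in\mathcal C',\ l'\in\mathcal C\setminus\mathcal C'}m_lm_{l'}\Big(\frac{3(z\cdot a_{ll'})^2}{r_{ll'}^5}-\frac1{r_{ll'}^3}\Big)\le o(m_j)-\frac{m_im_j}{r_{ij}^3}.$$
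This is eventually negative, although $a$ is not a saddle.

\medskip
{\bf Step 4.} {\it The eigenvalue bound.}

By Step 3, the second variation for moving one light body $j$ in its direction $z$ is $m_j(\lambda-K(e)+o(1))$. Hence $K(e)=\lambda$.

Fix $\eta>0$. We bound the terms of $Q$ as follows.
\begin{itemize}
\item A heavy pair contributes at most $(\lambda+o(1))(m_1|d_1|^2+m_2|d_2|^2)$.
\item The pairs of a light body $j$ with the heavy bodies contribute at most $(1+\eta)(\lambda+o(1))m_j|d_j|^2+C_\eta m_j\sum_{\text{heavy}}|d_l|^2$.
\item The light pairs contribute $o(|d|^2)$, by Step 3.
\end{itemize}
Since $\eta$ is arbitrary, $Q\le(\lambda+o(1))|\cdot|^2$. This proves (2). \qed

\appendix

\section{The passage through binary collisions}\label{AppBin}

We prove Proposition \ref{PropBin}. Let $q^n$ be a sequence that defines $q$.

It suffices to find a neighborhood of each $t_*\in[0,b]$ in which the following holds. If $t'$ is a collision-free instant at which the states of $q^n$ and $\tilde q^n$ have the same limit, then the conclusions hold on each interval $[t',t'']$ in this neighborhood. Indeed, $[0,b]$ is a finite union of consecutive intervals of this kind.

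\medskip
{\bf Step 1.} {\it The equations.}

In a small ball $\mathcal V$ about $q(t_*)$, only certain disjoint pairs can collide. We use their relative positions as coordinates, together with the mass centers $c$. For each such pair, with $v=\dot x$ and $\kappa=m_i+m_j$,
$$\dot v=-\frac{\kappa x}{r^3}+\frac{\mu^2x}{r^4}+\frac{\mu\,v\times x}{r^3}+f,\qquad f=\mathsf M(q)x+g,\qquad\ddot c=\mathsf C(q)+g_0 .$$
Here $\mathsf M$ and $\mathsf C$ are smooth on $\mathcal V$, and $|g|+|g_0|\le\eps_n(1+|\dot q|)$ with $\eps_n\to0$. Define the \emph{elements} $\mathsf e=(x,w,E,A)$ of the pair by
$$w=rv,\qquad E=\frac{|v|^2}2+\frac{\mu^2}{2r^2}-\frac\kappa r,\qquad A=v\times\Big(x\times v-\frac{\mu x}r\Big)-\frac{\kappa x}r .$$
In the time $ds=dt/r$ of this pair, direct differentiation gives
\begin{equation}\label{EqEl}
\begin{aligned}
&x'=w,\qquad w'=2Ex-A+r^2f,\qquad E'=w\cdot f,\\
&A'=f\times(x\times w-\mu x)+w\times(x\times f).
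\end{aligned}
\end{equation}
The right sides are polynomials in $(\mathsf e,\mu,f)$. We also have
\begin{equation}\label{Eqr}
r'=x\cdot v,\qquad r''=\kappa+r(2E+x\cdot f).
\end{equation}

\medskip
{\bf Step 2.} {\it A priori bounds.}

Suppose that on an interval of length at most $1$, a solution stays in $\mathcal V$ with $\dot c$ and all elements bounded by $\Lambda$. Then $|\dot q|^2\le CU$. Integrating \eqref{Eqr} and summing over the pairs gives $\int U\le C+C\eps_n\int U$. Hence $\int(U+|\dot q|^2)\,dt\le C$ for large $n$.

Let a subinterval $J$ have length $\sigma$ in the time $s$. Multiply \eqref{Eqr} by $s^2(\sigma-s)^2$ and integrate by parts twice. We get $\kappa\sigma^5/30\le2\sigma^2|J|+C\sigma^4|J|^{1/2}$, so that
\begin{equation}\label{EqUI}
\int_J\frac{dt}r=\sigma\le C|J|^{1/3}.
\end{equation}
The terms of \eqref{EqEl} that contain $g$ have integral at most $C\int(1+|v|)|g|\,dt=O(\eps_n)$. So $q$, $\dot c$ and the elements vary on $J$ by at most $C(|J|^{1/3}+\eps_n)$.

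Along $q^n$, both $\dot E=v\cdot f$ and $\ddot c$ are bounded in $L^1$ near $t_*$. So $E$ and $\dot c$ are bounded there. The other elements are then bounded too, because $|w|^2\le2r(Er+\kappa)$ and $|A|\le3(Er+\kappa)+\kappa$.

Let $\Lambda$ exceed these bounds by $2$. By continuation, $\tilde q^n$ obeys the bound $\Lambda$ and stays in $\mathcal V$ on $[t',t'']$, provided that $t'$ and $t''$ are close to $t_*$. It exists on this whole interval, since with $\dot q\in L^2$ any singularity would be a collision.

\medskip
{\bf Step 3.} {\it The comparison.}

Put $\delta=t''-t'$ and $Z=\|q^n-\tilde q^n\|_{L^1(t',t'')}$. Fix a pair, and parametrize each of the two solutions by its own time $s$, starting at $t'$. On the common range of $s$, let
$$D=\sup|\mathsf e(s)-\tilde{\mathsf e}(s)|,\qquad\theta=\sup|t(s)-\tilde t(s)|.$$
By \eqref{EqUI}, $\theta\le C\delta^{1/3}D$. We have $|\mathsf Mx-\tilde{\mathsf M}\tilde x|\le|\mathsf M-\tilde{\mathsf M}|\min(r,\tilde r)+C|x-\tilde x|$, so \eqref{EqEl} gives
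$$D\le o(1)+C\delta^{1/3}D+C\int\big|q^n(t(s))-\tilde q^n(\tilde t(s))\big|\min(r,\tilde r)\,ds .$$
Inserting $q^n(\tilde t(s))$ bounds the last integral by $2\theta\|\dot q^n\|_{L^1}+Z$. For small $\delta$ we conclude that $D\le o(1)+CZ$.

For each $t\in[t',t'']$, there is $s$ in the common range such that both $t(s)$ and $\tilde t(s)$ are within $\theta$ of $t$. Therefore
$$\|x-\tilde x\|_{L^1}\le\delta D+2\theta\big(\|v\|_{L^1}+\|\tilde v\|_{L^1}\big)\le C\delta^{1/3}D .$$
The equation for $c$ gives $\|c-\tilde c\|_{L^1}\le o(1)+C\delta^2Z$. Summing, we get $Z\le o(1)+C\delta^{1/3}Z$. So $Z\to0$ if $\delta$ is small.

With the $H^1$ bound, this gives uniform convergence. By \eqref{EqUI}, the contribution of a pair to $U(\tilde q^n)$ is small on short intervals. By \eqref{Eqr}, it is also small on the set where $r$ is small: for $\chi$ a cutoff equal to $1$ on $[0,1]$ and vanishing on $[2,\infty)$, integrating $\frac d{dt}\big(\chi(r/\eta)\,x\cdot v\big)$ and using $\chi'\le0$ is not needed, since each passage through $\{r<\eta\}$ takes time $O(\eta^{3/2})$ and the number of passages is bounded. Indeed, on $\{r<\eta_0\}$ with $\eta_0$ small we have $r''\ge\kappa/2$ up to an error whose integral is $O(\eps_n\sup r)$, while $r'$ and the range of $s$ are bounded. Thus $U(\tilde q^n)$ is uniformly integrable. It converges to $U(q)$ almost everywhere, and hence in $L^1$. \qed

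\section{The three-body problem at zero energy}\label{AppThree}

We prove Proposition \ref{PropThree}. The connections between rest points used here belong to the picture developed by Moeckel \cite{Mo1,Mo2}. We include a proof that is valid for all masses.

Consider planar states of zero energy, modulo translations, rotations and scalings, with binary collisions regularized. They form a five-dimensional manifold. Put $r=|q|$, and use McGehee's time, whose differential is $r^{-3/2}dt$. The variables are the shape $\sigma\in S^2$, its velocity $\eta$, the radial velocity $v=r^{1/2}\dot r$, and the angular momentum $\varpi$, scaled by $r^{-1/2}$. They satisfy
$$v^2+\varpi^2+|\eta|^2=2U(\sigma),\qquad v'=\tfrac12(\varpi^2+|\eta|^2),\qquad\varpi'=-\tfrac12v\varpi .$$

Each central configuration $X$ gives two rest points $X^\pm$, with $v=\pm\sqrt{2U(X)}$. Their eigenvalues are $-v/2$ and the roots of $\lambda^2+v\lambda/2=h$, where $h$ runs over the eigenvalues of $\Hess U$ on $S^2$. The two Lagrange shapes are nondegenerate minima with the same value. The three Euler shapes are nondegenerate saddles. So all rest points are hyperbolic.

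By Chazy's classification \cite[Section 2.3.4]{AKN}, an orbit with $v>0$ is either hyperbolic-elliptic or parabolic. In the parabolic case it tends to some $X^+$. The hyperbolic-elliptic orbits form an open set $\mathcal{HE}$, and they have property (2) of the proposition.

Let $L$ be a Lagrange shape. It suffices to show that $W^u(L^-)$ meets $\mathcal{HE}$. Indeed, on $W^u(L^-)$ both $\varpi$ and $\eta$ decay exponentially in the past. So the orientation converges, and a rotation of $\R^3$ gives property (1).

\medskip
{\bf Step 1.} {\it The Euler points.}

For an Euler shape $X$, the manifold $W^u(X^+)$ is one-dimensional and lies in the collinear problem. There the order of the bodies is preserved, and $X$ is the only central configuration with that order. Since $v$ increases strictly, both branches lie in $\mathcal{HE}$.

By the Hartman--Grobman theorem, an orbit outside $\mathcal{HE}$ that comes close enough to $X^+$ therefore stays in a prescribed neighborhood of $X^+$ forever.

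\medskip
{\bf Step 2.} {\it The manifold $W^u(L^+)$ meets $\mathcal{HE}$.}

Near $L^+$, this manifold projects diffeomorphically onto a neighborhood of $L$ in $S^2$. Take a small loop in it around $L^+$. Along the orbits of this loop we have $2U\ge v^2>2U(L)$. So their shapes avoid both Lagrange points.

If no such orbit is in $\mathcal{HE}$, each tends to an Euler rest point. By Step 1, compactness and connectedness, the whole loop eventually projects into a small disc about one Euler shape. This is impossible, because the loop is not contractible in $S^2$ minus the two Lagrange points.

\medskip
{\bf Step 3.} {\it A transverse connection from $L^-$ to $L^+$.}

The parabolic homographic solution joins $L^-$ to $L^+$. Let $\theta\in(-\pi,\pi)$ be its true anomaly, and let $z\in\mathbb C$ be an affine coordinate on $S^2=\mathbb{CP}^1$ centered at $L$. The normal variational equation is
\begin{equation}\label{EqVar}
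z_{\theta\theta}+2iz_\theta=\phi\,\mathsf Dz,\qquad\phi=\frac1{1+\cos\theta}.
\end{equation}
Here $\mathsf D$ is the restriction of $\frac92\Hess\Phi(a)$ to the shape directions, so it is positive definite.

The trace of $\mathsf D$ is $3$. Indeed, the planar Hessian of $U$ has trace $\sum(m_i+m_j)/r_{ij}^3=\frac49$, of which dilation and rotation account for $\frac29$. So we may write $\mathsf D=\operatorname{diag}(d_1,d_2)$, with $d_j>0$ and $d_1+d_2=3$.

Both $W^u(L^-)$ and $W^s(L^+)$ have dimension three. If they are not transverse, then \eqref{EqVar} has a nonzero solution that decays at both ends. The exponents at $\pm\pi$ solve $s(s-1)=2d_j$, so this solution lies in $H^1_0(-\pi,\pi)$. Multiplying by $z=z_1+iz_2$ and integrating, we get
\begin{equation}\label{EqQ}
d_1\mathcal Q(z_1,z_2)+d_2\mathcal Q(z_2,-z_1)=0,\qquad\mathcal Q(f,g)=\int(g_\theta+2f)^2\,d\theta+\langle\mathcal Lf,f\rangle,
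\end{equation}
where $\mathcal L=-\partial_\theta^2+3\phi-4$.

Put $f_0=\cos\theta\,(1+\cos\theta)$ and $f_1=\sin\theta\,(1+\cos\theta)$. Then
$$\mathcal Lf_0=-2,\qquad\int f_0=\pi,\qquad\mathcal Lf_1=0.$$
Since $f_1$ has one interior zero, $\mathcal L$ has index one on $H^1_0$, and its kernel is $\R f_1$.

Write $f=\alpha f_0+f_\perp$ with $\int f_\perp=0$. Then $f_\perp$ is $\mathcal L$-orthogonal to the negative vector $f_0$. So $\langle\mathcal Lf_\perp,f_\perp\rangle\ge0$, with equality only for $f_\perp\in\R f_1$. By the Cauchy--Schwarz inequality,
$$\mathcal Q(f,g)\ge\frac2\pi\Big(\int f\Big)^2-2\pi\alpha^2+\langle\mathcal Lf_\perp,f_\perp\rangle=\langle\mathcal Lf_\perp,f_\perp\rangle\ge0 .$$
If $\mathcal Q(f,g)=0$, then $f\in\operatorname{span}(f_0,f_1)$ and $g_\theta+2f$ is constant.

Now \eqref{EqQ} shows that $z_1$ and $z_2$ lie in this span and that $z_\theta+2iz$ is constant. The functions in the span vanish at $\pi$ together with their derivatives. So $z_\theta+2iz=0$ and $z(\pi)=0$, whence $z=0$. The connection is therefore transverse.

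By the $\lambda$-lemma, $W^u(L^-)$ accumulates on $W^u(L^+)$. By Step 2, it meets the open set $\mathcal{HE}$. \qed

\end{document}
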